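\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\Cl{\operatorname{Cl}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Aut{\operatorname{Aut}}
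\newcommand\Lip{\operatorname{Lip}}
\newcommand\vol{\operatorname{vol}}
\newcommand\eps{\varepsilon}
\newcommand\leg[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title{Class groups of quadratic fields along linear patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC(n)$ be the $2$-part of the group of squares in the narrow class group of $\Q(\sqrt n)$. Smith proved that $\cC(n)$ follows the law predicted by Cohen, Lenstra and Gerth. We prove that $\cC(\psi_1(x)),\dots,\cC(\psi_t(x))$ are asymptotically independent for every system of affine-linear forms $\psi_1,\dots,\psi_t$ of finite complexity. Thus, for any $t$, we can count asymptotically the $t$-term arithmetic progressions along which these groups take prescribed values. The main step is to show that each level set of $\cC$ is Gowers uniform of every order.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
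\tableofcontents

\noindent\textsc{notation}. The parameter $N$ tends to infinity, $[N]:=\{1,\dots,N\}$, and $L:=\log\log N$. ``Almost all'' means all but $o(N)$. We use $\E$ for an average over a finite set and $\mathbf E$ for an expectation over auxiliary random choices. A function is $1$-bounded if its modulus never exceeds $1$, and $\|x\|$ is the distance from $x\in\R$ to $\Z$. For $\omega\in\{0,1\}^s$, the notation $f^{[\omega]}$ means $f$ if $\omega$ has an even number of ones and $\overline f$ otherwise. Implied constants, and the small positive constant $c$, may depend on any parameters held fixed as $N\to\infty$. Class groups are written additively.

\section{Introduction}

For a nonzero integer $n$ put
\[ \cC(n):=2\Cl^+(\Q(\sqrt n))[2^\infty], \]
where $\Cl^+$ is the narrow class group. Genus theory gives the $2$-rank of $\Cl^+$, and $\cC(n)$ carries the remaining information about its $2$-part. For $u\in\{0,1\}$ the Cohen--Lenstra measure \cite{cl} on finite abelian $2$-groups is
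\[ \mu_u(A):=\frac{1}{|A|^u\,|\Aut A|}\prod_{i>u}(1-2^{-i}). \]
Gerth \cite{gerth-ext} conjectured that $\cC(n)$ has law $\mu_0$ for negative $n$ and law $\mu_1$ for positive $n$. Fouvry and Kl\"uners \cite{fk} confirmed the resulting prediction for the $4$-rank, and the whole conjecture is now a theorem of Smith \cite{smith17,smith1,smith2}.

The heuristic treats the class group as a random object, so one expects additive relations between discriminants to have no effect on it.

\begin{question}\label{question}
Let $(n_1,\dots,n_t)$ run over a linear pattern, such as the $t$-term arithmetic progressions. Are $\cC(n_1),\dots,\cC(n_t)$ asymptotically independent?
\end{question}

The distribution of a single $\cC(n)$ does not decide this. Together with Szemer\'edi's theorem it produces long progressions on which $\cC$ is constant. It does not count them, and it says nothing about progressions with different prescribed groups.

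Earlier joint distribution results concern multiplicatively related fields and the $4$-rank. Fouvry and Kl\"uners \cite{fk-spiegel} found the joint law for $\Q(\sqrt d)$ and $\Q(\sqrt{-d})$, which are correlated by reflection. Xu and Zhu \cite{xz} recently proved independence for $\Q(\sqrt{-d})$ and $\Q(\sqrt{-d_0d})$ with $d_0>1$ fixed and squarefree. For additively related fields there are constructions of sparse families with simultaneous divisibility properties, as in the work of Iizuka \cite{iizuka}. We know of no previous answer to Question \ref{question}, even for progressions of length three.

Following Green and Tao \cite{gt-linear}, a system of nonconstant affine-linear forms $\psi_1,\dots,\psi_t:\Z^D\to\Z$ has \emph{finite complexity} if no two of their linear parts are proportional. Our main result answers the question for all such systems.

\begin{theorem}[Independence along linear patterns]\label{main}
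Let $\psi_1,\dots,\psi_t:\Z^D\to\Z$ be a system of finite complexity, with fixed linear parts and with constant terms $O(N)$. Let $K\subseteq[-N,N]^D$ be a convex set on which no $\psi_i$ vanishes. Put $u_i=1$ if $\psi_i>0$ on $K$, and $u_i=0$ otherwise. Then for any finite abelian $2$-groups $A_1,\dots,A_t$,
\begin{multline*}
\#\{x\in K\cap\Z^D:\cC(\psi_i(x))\cong A_i\text{ for }i=1,\dots,t\}\\
=\vol(K)\prod_{i=1}^t\mu_{u_i}(A_i)+o(N^D).
\end{multline*}
\end{theorem}

\begin{corollary}
For any $t$ and any finite abelian $2$-groups $A_0,\dots,A_{t-1}$, the number of $(n,h)\in[N]^2$ such that
\[ 2\Cl(\Q(\sqrt{-n-jh}))[2^\infty]\cong A_j\qquad(0\leq j<t) \]
is asymptotic to $\gamma^tN^2/\prod_j|\Aut A_j|$, where $\gamma=\prod_{i\geq1}(1-2^{-i})=0.2887\ldots$.
\end{corollary}

\emph{Remarks.} By an affine substitution, $x$ may be confined to any fixed residue class. The integers divisible by the square of a prime greater than $w$ have upper density $O(1/w)$, so one may also restrict to those $x$ for which all the $\psi_i(x)$ are fundamental discriminants. Narrow class groups may be replaced by ordinary ones; see the remark after Lemma \ref{presentation}. Our method does not apply to systems of infinite complexity, such as $n,n+1$, or to the odd part of the class group.\vspace{8pt}

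For a function $f$ supported on $[N]$, the Gowers norm $\|f\|_{U^s[N]}$ is the $2^s$th root of
\[ \sum_{n\in\Z,\,h\in\Z^s}\ \prod_{\omega\in\{0,1\}^s}f^{[\omega]}(n+\omega\cdot h), \]
normalised so that $1_{[N]}$ has norm $1$. Given a sign $\pm$, with $u=1$ for $+$ and $u=0$ for $-$, and a finite abelian $2$-group $A$, define
\[ f_A(n):=1_{\cC(\pm n)\cong A}-\mu_u(A)\qquad(n\geq1). \]

\begin{theorem}[Gowers uniformity]\label{uniform}
For either sign, every $A$ and every $s\geq2$ we have $\|f_A1_{[N]}\|_{U^s[N]}=o(1)$.
\end{theorem}

Theorem \ref{main} follows from this and the generalised von Neumann theorem, in the bounded case of \cite[Lemma 4.4 and Proposition 7.1]{gt-linear}. That result gives an $s$, depending on the system, with the following property. If $f_1,\dots,f_t$ are $1$-bounded and supported on $[N']$ with $N'\asymp N$, and one of them has $U^s[N']$-norm $o(1)$, then $\sum_{x\in K\cap\Z^D}\prod_if_i(|\psi_i(x)|)=o(N^D)$. Write each indicator function in Theorem \ref{main} as $\mu_{u_i}(A_i)+f_{A_i}$ and expand. Only the constant term survives.

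\section{An outline of the proof}

We use the terminology of \cite[\S\S1--2]{gt-nil} for nilmanifolds $G/\Gamma$, polynomial sequences, Mal'cev bases and equidistribution. The inverse theorem for the Gowers norms reads as follows. For each $s$ and $\delta>0$ there are finitely many filtered nilmanifolds such that any $1$-bounded $f$ with $\|f\|_{U^{s+1}[N]}\geq\delta$ satisfies
\[ |\E_{n\in[N]}f(n)F(g(n)\Gamma)|\gg_{s,\delta}1 \]
on one of them, for some polynomial sequence $g$ and some $F$ with $\|F\|_{\Lip}\leq1$. This is due to Green and Tao \cite{gt-u3} for $s=2$, and to Green, Tao and Ziegler for $s=3$ \cite{gtz-u4} and in general \cite{gtz}. It reduces Theorem \ref{uniform} to the next statement.

\begin{proposition}[Nilsequences]\label{nil}
Fix a filtered nilmanifold $G/\Gamma$ and a Mal'cev basis. Then $\sum_{n\leq N}f_A(n)F(g(n)\Gamma)=o(N)$, uniformly over polynomial sequences $g$ and functions $F$ with $\|F\|_{\Lip}\leq1$.
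\end{proposition}

We shall reduce this in turn to an estimate on progressions. A \emph{step function} is a function $h=\sum_Pc_P1_P$ with $|c_P|\leq1$, where $P$ runs over $\exp(O(L^3))$ disjoint progressions in $[N]$, each of common difference $\exp(O(L^3))$.

\begin{proposition}[Progressions]\label{major}
We have $\sum_{n\leq N}f_A(n)h(n)=o(N)$, uniformly over step functions $h$.
\end{proposition}

Both propositions depend on one algebraic fact, proved in \S\ref{sec-alg}. The group $\cC(n)$ is presented by an integer matrix indexed by the ramified primes. Let $k+2$ of these primes vary. Modulo $2^k$, the matrix is then a sum of matrices each of which ignores one of the variables. Modulo $2^{k+1}$ there is one further term, made of explicit symbols. We exploit this in three steps.

\begin{enumerate}
\item[\emph{Step 1}] (The $4$-rank) The Legendre symbols between the large prime factors of $n$ are equidistributed. This gives the law of the $4$-rank. It also shows that the kernel vectors of the matrix modulo $2$ are well spread over the primes.
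\item[\emph{Step 2}] (The higher ranks) To pass from level $2^k$ to level $2^{k+1}$ we must bound a character sum. Using Step 1, we select $k+2$ primes so that exactly one symbol occurs in it. The Cauchy--Schwarz inequality removes everything else, and the Chebotarev theorem gives cancellation. This proves Proposition \ref{major}.
\item[\emph{Step 3}] (Nilsequences) A nilsequence is, up to a small error, a step function plus equidistributed pieces of mean zero. Against such a piece, the same use of Cauchy--Schwarz removes the class group altogether.
\end{enumerate}

The principle behind Step 2, that the top-order variation of the class group over a grid of primes is a Frobenius symbol, is Smith's \cite{smith17,smith1}, and the case $h=1$ of Proposition \ref{major} is his theorem. We cannot simply quote his general result \cite[Theorem 2.14]{smith2}, since it prescribes only the square classes of $n$ at finitely many fixed places. We implement the principle by lifting Frobenius elements at random to words in a free product. The symbols are then defined for all tuples of primes and can be estimated in a box norm. The description of class groups by Fox derivatives of such words comes from arithmetic topology; see Morishita \cite{morishita}. Step 1 follows the random matrix approach of Gerth \cite{gerth4} and Smith \cite{smith17}. Step 3 is a multilinear version of the arguments applied to multiplicative functions by K\'atai \cite{katai}, Green and Tao \cite{gt-mobius}, Frantzikinakis and Host \cite{fh} and Matthiesen \cite{matthiesen}.

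\section{Cylinder products}

Let $I=I_0\times\dots\times I_m$ be a product of finite sets, with $m\geq 1$. A \emph{cylinder product} on $I$ is a function $b_0\cdots b_m$, where $b_i$ is $1$-bounded and does not depend on the $i$th coordinate. The \emph{box norm} is defined by
\[ \|f\|_\Box^{2^{m+1}}:=\E_{x,x'\in I}\prod_{\omega\in\{0,1\}^{m+1}}f^{[\omega]}(x^\omega), \]
where $x^\omega$ has $i$th coordinate $x_i$ if $\omega_i=0$ and $x_i'$ if $\omega_i=1$. The following lemma is standard; the argument goes back at least to Babai, Nisan and Szegedy \cite{bns}.

\begin{lemma}\label{cylinder}
For $0\leq i\leq m$ let $\Phi_i$ be a map on $I$ which takes at most $V$ values and does not depend on the $i$th coordinate. If $b$ is a $1$-bounded function of $(\Phi_0,\dots,\Phi_m)$, then $|\E_{x\in I}b(x)f(x)|\leq V^{m+1}\|f\|_\Box$ for every $f$.
\end{lemma}

\begin{proof}
Splitting according to the values of the $\Phi_i$ expresses $b$ as a sum of at most $V^{m+1}$ cylinder products. For a cylinder product, apply Cauchy--Schwarz once in each coordinate.
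\end{proof}

\section{A presentation of the class group}\label{sec-alg}

For odd primes $p$ put $p^*:=(-1)^{(p-1)/2}p$. Fix a value $2^*\in\{1,-4,8,-8\}$. Let $\cP$ consist of the odd primes up to $N$, together with $2$ if $2^*\neq1$. For nonempty $S\subseteq\cP$ let $K_S$ be the quadratic field of discriminant $\prod_{p\in S}p^*$. Let $\Cl_S$ be the $2$-part of its narrow class group, and $H_S$ the corresponding class field. If $d\neq1$ is squarefree with no prime factor above $N$, then $\Q(\sqrt d)$ is one of the $K_S$, for a value of $2^*$ that depends only on $d$ modulo $8$.

Let $\Omega$ be the compositum of all the $H_S$. Then $\cG:=\Gal(\Omega/\Q)$ is a finite $2$-group. No prime outside $\cP$ ramifies in $\Omega$. At $p\in\cP$, each completion of each $H_S$ lies in $\Q_p^{\mathrm{ur}}(\sqrt{p^*})$, so the inertia groups have order $2$.

For each $p\in\cP$ choose a prime $\mathfrak P_p$ of $\Omega$ above $p$. Let $\tau_p$ generate its inertia group, and let $\sigma_p$ be its Frobenius element fixing $\sqrt{p^*}$. The conjugates of the $\tau_p$ generate $\cG$ by Minkowski's theorem. Since $\cG$ is a $2$-group, so do the $\tau_p$ themselves. We therefore have a surjection
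\[ \pi:\cF:=\langle\gamma_p\ (p\in\cP)\mid\gamma_p^2=1\rangle\to\cG,\qquad\gamma_p\mapsto\tau_p. \]
Choose words $w_p\in\cF$ with $\pi(w_p)=\sigma_p$. These choices are made once and serve for every $S$. In this section they are arbitrary.

Given a word $w=\gamma_{\ell_1}\gamma_{\ell_2}\cdots$, let $\eps_p(j)\in\{0,1\}$ be the parity of the number of $i<j$ with $\ell_i=p$. Define an integer matrix $M=M(S)$, indexed by $S\times S$, by
\begin{equation}\label{M-def}
M_{ab}:=\sum_{j:\,\ell_j=b}\ \prod_{p\in S}(1-2\eps_p(j))\qquad(a\neq b),
\end{equation}
computed in the word $w_a$. The diagonal is chosen so that each row has sum zero.

\begin{lemma}[Presentation]\label{presentation}
Write $K_S=\Q(\sqrt d)$ with $d$ squarefree, and let $\Z_{2,0}^S$ be the module of vectors in $\Z_2^S$ with sum zero.
\begin{enumerate}
\item[(i)] The quotient of $\Z_{2,0}^S$ by the span of the rows of $M$ is isomorphic to $\cC(d)$.
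\item[(ii)] For $a\neq b$, $(-1)^{M_{ab}}$ is the Kronecker symbol $\leg{b^*}{a}$. If $b$ is odd this equals $\leg ab$.
\item[(iii)] If $d<0$, the row of any odd prime is in the $\Z_2$-span of the other rows.
\item[(iv)] If $d>0$ and $b\in S$ is odd, then $\prod_{a\mid d}(-1)^{M_{ab}}=\leg{-1}b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Cl_S$ with $\Gal(H_S/K_S)$. In $\Gal(H_S/\Q)$, the element $\tau_p$ is trivial if $p\notin S$, and is an involution outside $\Cl_S$ if $p\in S$. As $(\tau_a\tau_b)(\tau_b\tau_{b'})=\tau_a\tau_{b'}$, there is a homomorphism $\lambda:\Z_{2,0}^S\to\Cl_S$ with $\lambda(e_a-e_b)=\tau_a\tau_b$.

Suppose that the letters of a word which belong to $S$ are $b_1,\dots,b_{2l}$, in that order. The image of the word is then $\lambda(e_{b_1}-e_{b_2}+\dots-e_{b_{2l}})$. In particular $\lambda$ is onto. Exactly one of $w_a$ and $w_a\gamma_a$ has an even number of letters from $S$. By \eqref{M-def}, its alternating sum is the row $M_a$. Its image is a Frobenius element at $a$ which fixes $K_S$. Hence $\lambda(M_a)$ is the class of the ramified prime $\mathfrak p_a$ of $K_S$.

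By genus theory, $\Cl_S$ has $2$-rank $|S|-1$ and $\Cl_S[2]$ is generated by the $\mathfrak p_a$. The first fact gives $\ker\lambda\subseteq2\Z_{2,0}^S$, so that $\lambda^{-1}(\Cl_S[2])=\frac12\ker\lambda$. The second shows that the rows generate $\frac12\ker\lambda$ modulo $\ker\lambda$. By Nakayama's lemma they span $\frac12\ker\lambda$. The quotient in (i) is therefore $\Cl_S/\Cl_S[2]\cong2\Cl_S$.

For (ii), $M_{ab}$ has the parity of the number of letters $\gamma_b$ in $w_a$, and $\tau_p$ moves $\sqrt{b^*}$ only when $p=b$. The second assertion is quadratic reciprocity.

If $d<0$ then $\prod_{a\mid d}\mathfrak p_a=(\sqrt d)$ is trivial in $\Cl_S$. So $\sum_{a\mid d}M_a$ lies in $\ker\lambda$, which is twice the span of the rows. This is a relation in which the row of each $a\mid d$ has an odd coefficient, and (iii) follows.

Finally, the zero row sums give $(-1)^{M_{bb}}=\leg{d/b^*}{b}$. The product in (iv) is thus $\leg{d/b^*}b\leg{d/b}b=\leg{-1}b$.
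\end{proof}

\emph{Remark.} For $d>0$ the kernel of $\Cl^+\to\Cl$ has order at most $2$ and is generated by $(\sqrt d)$. If $d$ has a prime factor $b\equiv3\pmod4$, then by (iv) this class is not a square, so the kernel is a direct summand. Thus $2\Cl^+\cong2\Cl$ for almost all $n$. A set of $o(N)$ values of $\psi_i$ accounts for only $o(N^D)$ points in Theorem \ref{main}.\vspace{8pt}

For distinct $a,b\in\cP$ and $T\subseteq\cP\setminus\{a,b\}$, define the \emph{symbol}
\[ [a;b,T]:=\sum_{j:\,\ell_j=b}\ \prod_{p\in T}\eps_p(j), \]
again computed in $w_a$.

\begin{lemma}[Expansion]\label{expansion}
Let $k\geq1$ and $m=k+1$. Fix $S_0\subseteq\cP$, and let $p_0,\dots,p_m$ vary over disjoint subsets of $\cP\setminus S_0$. Put $U=\{p_0,\dots,p_m\}$, and label the row and column of $p_i$ by the index $i$. Then
\[ M(S_0\cup U)\equiv M^{(0)}+\dots+M^{(m)}+2^k\Theta\pmod{2^{k+1}}, \]
where the matrices on the right are integral with zero row sums, $M^{(i)}$ does not depend on $p_i$, and $\Theta$ is supported on $U\times U$ with
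\[ \Theta_{ab}=[a;b,U\setminus\{a,b\}]\qquad(a\neq b). \]
\end{lemma}

\begin{proof}
Multiply out the factors with $p\in U\setminus\{b\}$ in \eqref{M-def}:
\[ M_{ab}=\sum_{T\subseteq U\setminus\{b\}}(-2)^{|T|}\sum_{j:\,\ell_j=b}\ \prod_{p\in S_0\cup\{b\}}(1-2\eps_p(j))\prod_{p\in T}\eps_p(j). \]
The term indexed by $T$ depends only on $S_0$, $a$, $b$ and $T$. If some $p_i$ lies outside $T\cup\{a,b\}$, assign the term to $M^{(i)}_{ab}$ for the least such $i$. Otherwise $|T|\geq k$, because $|U|=k+2$. The term then vanishes modulo $2^{k+1}$ unless $a,b\in U$ and $T=U\setminus\{a,b\}$, and in that case it is congruent to $2^k[a;b,T]$. Complete each matrix by making its row sums zero.
\end{proof}

\section{Cancellation in the symbols}\label{sec-symbols}

Fix $k\geq1$ and put $m=k+1$. Define disjoint sets of primes
\begin{align*}
R_i&:=\Big\{p:\frac{iL}{10m}<\log\log p\leq\frac{(i+1)L}{10m}\Big\}\qquad(1\leq i\leq m),\\
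R_0&:=\{p:L/2<\log\log p\leq2L/3\}.
\end{align*}
The primes of $R_1,\dots,R_m$ are at most $Z_1:=\exp((\log N)^{1/5})$.

We now make the choices of \S\ref{sec-alg} at random. Let $W=\F_2\wr\F_2^k$ be the group of pairs $(f,v)$, with $f:\F_2^k\to\F_2$ and $v\in\F_2^k$, under the law
\[ (f,v)(f',v')=(f+f'(\cdot+v),v+v'). \]
Let $\cF_0$ be the intersection of the kernels of all homomorphisms $\cF\to\cG\times W$. It has finite index. First choose the primes $\mathfrak P_p$ uniformly and independently. Then choose the cosets $w_p\cF_0$ uniformly and independently among those lying in $\pi^{-1}(\sigma_p)$, and let $w_p$ be a fixed representative of the chosen coset.

\begin{proposition}\label{symbols}
Let $X_0,\dots,X_m$ be powers of two and let $J$ be an interval. On the integer points of $\prod_i(X_i,2X_i]$ put
\[ \chi(p_0,\dots,p_m):=(-1)^{[p_0;p_1,\{p_2,\dots,p_m\}]} \]
if $p_i\in R_i$ for all $i$ and $p_0\cdots p_m\in J$, and put $\chi:=0$ otherwise. Then $\mathbf E\|\chi\|_\Box\ll\exp(-(\log N)^c)$, with constants depending only on $k$.
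\end{proposition}

We use the following form of the Chebotarev theorem \cite[Theorem 1.3]{lo}. Let $E/\Q$ be Galois of degree $n>1$ and discriminant $\Delta$. For $x\geq\exp(10n\log^2|\Delta|)$, the number of primes up to $x$ with Frobenius class $C$ is
\begin{equation}\label{cheb}
\frac{|C|}{n}\operatorname{Li}(x)+O(x^\beta)+O\big(x\exp(-c\sqrt{n^{-1}\log x})\big).
\end{equation}
Here $\beta$ is the exceptional zero of $\zeta_E$, and its term is omitted if there is none. This zero is real and simple. By Stark \cite[Theorem 3]{stark}, it is a zero of the zeta function of a quadratic subfield of $E$.

\begin{proof}[Proof of Proposition \ref{symbols}]
We may assume that each $(X_i,2X_i]$ meets $R_i$. Writing $p=(p_1,\dots,p_m)$, we have
\begin{equation}\label{box-expand}
\|\chi\|_\Box^{2^{m+1}}=\E_{p,p'}\Big|\E_{p_0}\prod_{\omega\in\{0,1\}^m}\chi(p_0,p^\omega)\Big|^2.
\end{equation}
By the Landau--Page theorem \cite[Chapter 14]{davenport}, at most one primitive quadratic character of conductor at most $Z_1^{2m}$ has a real zero greater than $1-c/\log Z_1$. If there is one, let $p_*$ be a prime dividing its conductor. Discard the pairs $(p,p')$ which contain $p_*$ or have some $p_i=p_i'$. They form a proportion $O(\exp(-(\log N)^{1/(10m)}))$ of all pairs.

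Fix a remaining pair with $p_i,p_i'\in R_i$ for all $i$, and let $V$ be the set of these $2m$ primes. Index the coordinates of $\F_2^k$ by $2,\dots,m$. Define a surjection $\phi:\cF\to W$ by
\[ \gamma_{p_1},\gamma_{p_1'}\mapsto(1_{\{0\}},0),\qquad\gamma_{p_i},\gamma_{p_i'}\mapsto(0,e_i)\quad(2\leq i\leq m), \]
with all other generators mapping to the identity. Put $\theta(f,v):=(-1)^{f(1,\dots,1)}$, a function of mean zero on $W$. Modulo $2$, the value at $(1,\dots,1)$ of the first component of $\phi(w)$ is
\[ \sum_{j:\,\ell_j\in\{p_1,p_1'\}}\ \prod_{i=2}^m\big(\eps_{p_i}(j)+\eps_{p_i'}(j)\big). \]
For $w=w_{p_0}$ this is the sum of the $2^m$ symbols occurring in \eqref{box-expand}. The inner average there is therefore
\begin{equation}\label{inner}
\frac1{X_0}\sum_{p_0\in R_0\cap J'}\theta(\phi(w_{p_0})),
\end{equation}
where $J'\subseteq(X_0,2X_0]$ is an interval independent of the random choices.

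Put $\overline W:=W/\phi(\ker\pi)$. Then $\phi$ induces a surjection $\overline\phi:\cG\to\overline W$. We claim that $\overline W$ and $\overline\phi$ depend only on the $\mathfrak P_v$ with $v\in V$. Let $\cG'$ be the subgroup generated by all inertia groups at primes outside $V$; it involves no choices. Let $\cF_V$ be generated by the $\gamma_v$ with $v\in V$, and let $\cF'$ be the normal closure of the other generators. Then $\cF=\cF_V\cF'$, $\pi(\cF')=\cG'$ and $\phi(\cF')=1$. Hence
\[ \phi(\ker\pi)=\phi(\pi^{-1}(\cG'))=\phi(\cF_V\cap\pi^{-1}(\cG')), \]
which depends only on the $\tau_v$. The map $\overline\phi$ kills $\cG'$, so it is determined by its values on the $\tau_v$. This proves the claim.

Condition on the $\mathfrak P_v$ with $v\in V$. The field $E$ cut out by $\overline\phi$ has degree $O(1)$. It is unramified at primes outside $V$ and tamely ramified in $V$, so $\log|\Delta|\ll\log Z_1$. Its quadratic subfields have conductors dividing $\prod_{v\in V}v$. Since $p_*\notin V$, any exceptional zero satisfies $\beta\leq1-c/\log Z_1$.

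Under this conditioning the elements $\phi(w_{p_0})$, $p_0\in R_0$, are independent. Indeed $\overline\phi(\sigma_{p_0})$ depends only on $\mathfrak P_{p_0}$ and is uniform in the Frobenius class of $p_0$ in $\overline W$, and $\phi(w_{p_0})$ is an independent uniform lift of it to $W$. Consequently the conditional mean of $\theta(\phi(w_{p_0}))$ is the value at this Frobenius class of a $1$-bounded class function of mean zero on $\overline W$.

We have $\log X_0\gg(\log N)^{1/2}$, whereas $\log Z_1=(\log N)^{1/5}$. So \eqref{cheb} applies, and shows that \eqref{inner} has conditional mean $O(\exp(-c(\log N)^{1/4}))$. (If $E=\Q$ the mean is zero.) Its conditional variance is at most $1/X_0$. Insert these bounds in \eqref{box-expand} and apply H\"older's inequality.
\end{proof}

\section{Step 1: The $4$-rank}

We begin by reformulating Proposition \ref{major}. Write $\pm n=l^2d$ with $d$ squarefree. The terms with $l>l_0$ contribute $O(N/l_0)$, and for fixed $l$ the function $n\mapsto h(l^2n)$ is again a step function. It is therefore enough to sum over the set $\cD$ of squarefree $d$, with $2<|d|\leq N$, having a fixed sign and a fixed residue modulo $8$. This fixes $u$ and $2^*$.

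For $d\in\cD$ write $\Q(\sqrt d)=K_S$, and let $a_0$ be the largest prime of $S$. List $S$ in increasing order. Delete the column $a_0$ from $M(S)$, and if $u=0$ delete the row $a_0$ too. The result $M'(d)$ has $|S|-1$ columns and $|S|-1+u$ rows. By Lemma \ref{presentation}, $\cC(d)$ is the quotient of $\Z_2^{|S|-1}$ by its rows.

Put $r_j(A):=\dim_{\F_2}2^{j-1}A/2^jA$ and $r_j(d):=r_j(\cC(d))$. Let $\nu(\rho_1,\dots,\rho_k)$ be the $\mu_u$-probability that $r_j=\rho_j$ for all $j\leq k$. If $2^{k-1}A=0$, then $A$ is determined among finite abelian $2$-groups by $r_1(A),\dots,r_k(A)$. So Proposition \ref{major} follows if we prove, for all $k\geq1$, all $\rho_1,\dots,\rho_k$ and all step functions $h$, that
\begin{equation}\label{ranks}
\sum_{d\in\cD}\big(1_{r_j(d)=\rho_j\ (j\leq k)}-\nu(\rho_1,\dots,\rho_k)\big)h(|d|)=o(N).
\end{equation}

Put $\cX:=\F_2^{S\setminus\{a_0\}}$. Put $\cY:=\cX$ if $u=0$, and $\cY:=\F_2^S$ if $u=1$, so that $\cX\subseteq\cY\subseteq\F_2^S$. The matrix $M'(d)$ defines a bilinear form $\beta_d$ on $\cY\times\cX$, whose right kernel has dimension $r_1(d)$. Take the sets $R_0,\dots,R_m$ of \S\ref{sec-symbols}, for any fixed $m\geq2$. A form on $\cY\times\cX$ is \emph{$\eta$-balanced} if each $S\cap R_i$ is nonempty and
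\begin{equation}\label{balanced}
\big|\E_{a\in S\cap R_i}(-1)^{y_a+x_a}\big|\leq\eta\qquad(0\leq i\leq m)
\end{equation}
whenever $y$ is in its left kernel, $x$ is in its right kernel, and $(y,x)\neq(0,0)$.

\begin{proposition}[\emph{Step 1}]\label{step1}
The estimate \eqref{ranks} holds for $k=1$. For each fixed $\eta>0$, the form $\beta_d$ is $\eta$-balanced for almost all $d\in\cD$.
\end{proposition}

Put $Z:=\exp(L^4)$. Let $S^-$ be the set of primes of $S$ up to $Z$, and let $S^+:=S\setminus S^-$.

\begin{definition}\label{typical-def}
We call $d\in\cD$ \emph{typical} if the following hold.
\begin{enumerate}
\item[(T1)] $|S|\leq2L$ and $|S^-|\leq\sqrt L$. The set $S$ contains at least $L/3$ primes congruent to $3$ modulo $4$, and at least $L/(20m)$ primes from each $R_i$. The prime $a_0$ lies in no $R_i$.
\item[(T2)] If $a\neq1$ is, up to sign, a product of distinct primes of $S^-$ (possibly empty), then $\leg ab=-1$ for some $b\in S^+$.
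\end{enumerate}
\end{definition}

Almost all $d\in\cD$ are typical; this is shown in Appendix \ref{app-typical}.

The \emph{shape} of $d$ is the following information, with primes referred to by their positions in $S$. It records $|S|$. For each prime it records the residue modulo $4$, and which of the sets $S^-,R_0,\dots,R_m$ contains it, if any. It also records $M_{ab}$ modulo $2$ whenever $a\neq b$ and one of $a,b$ is in $S^-$. By Lemma \ref{presentation}(ii), the shape decides whether $d$ is typical. The shape and the vector
\[ \mathbf s(d):=\Big(\leg ab\Big)_{a<b,\ a,b\in S^+} \]
together determine $\beta_d$. The next lemma is proved in Appendix \ref{app-legendre}.

\begin{lemma}\label{legendre}
For each typical shape, each step function $h$, and each nonempty product $\zeta(d)$ of distinct coordinates of $\mathbf s(d)$, the sum of $\zeta(d)h(|d|)$ over the $d\in\cD$ of that shape is $O(N\exp(-cL^4))$.
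\end{lemma}

There are $\exp(O(L^2))$ possibilities for a typical shape together with a value of $\mathbf s(d)$. By Fourier inversion, then, in a sum against $h$ of any bounded function of the shape and $\mathbf s(d)$, we may replace $\mathbf s(d)$ by a uniformly random vector at a cost of $o(N)$.

Let $\cE$ be the quotient of $\F_2^{S^+}$ by the constant vectors, put $\kappa:=\dim\cE$, and write $y\mapsto\bar y$ for the projection $\cY\to\cE$. Changing the sign of the coordinate $\leg ab$ adds $(y_a+y_b)(x_a+x_b)$ to $\beta_d(y,x)$. These forms are a basis for the symmetric bilinear forms on $\cE$. Hence Proposition \ref{step1} is a consequence of the following lemma.

\begin{lemma}
Let $d$ be typical and let $\Lambda$ be a uniformly random symmetric bilinear form on $\cE$. Put $\beta(y,x):=\beta_d(y,x)+\Lambda(\bar y,\bar x)$. Then, uniformly in $d$, the right kernel of $\beta$ has dimension $\rho$ with probability $\nu(\rho)+o(1)$, and $\beta$ is $\eta$-balanced with probability $1-o(1)$.
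\end{lemma}

\begin{proof}
Both $\cX$ and $\cY$ map onto $\cE$. The kernels $\cX_0$ and $\cY_0$ have dimensions $|S^-|$ and $|S^-|+u$. We record three facts.

(a) \emph{The right kernel of $\beta$ meets $\cX_0$ trivially, and the left kernel meets $\cY_0$ trivially.} This does not involve $\Lambda$. The deleted row and column are combinations of the others, so we may compute with $M$. For $0\neq x\in\cX_0$ and $b\in S^+$, the sign $(-1)^{(Mx)_b}$ is the Legendre symbol of $\prod_{x_a=1}a^*$ modulo $b$. By (T2) it is $-1$ for some $b$. Any $y\in\cY_0$ can be written as $y'+\iota\sum_{a\mid d}e_a$, where $y'$ is supported on $S^-$, $\iota\in\{0,1\}$, and $\iota=0$ if $u=0$. By Lemma \ref{presentation}(ii) and (iv), $(-1)^{(yM)_b}$ is the Legendre symbol of $(-1)^\iota\prod_{y'_a=1}a$ modulo $b$. If $y\neq0$, then (T2) applies again.

(b) \emph{The alternating form $\alpha(x,x'):=\beta(x,x')+\beta(x',x)$ on $\cX$ does not depend on $\Lambda$, and has rank at least $L/3-2$.} By reciprocity, its submatrix on the primes congruent to $3$ modulo $4$, other than $a_0$, is the all-ones matrix minus the identity. Such a matrix has corank at most one.

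(c) \emph{If $z_1,\dots,z_j\in\cE$ are independent, then $(\Lambda(\cdot,z_i))_{i\leq j}$ is uniform on the $2^{j\kappa-\binom j2}$ tuples of functionals $(l_i)$ with $l_i(z_{i'})=l_{i'}(z_i)$.} To see this, extend the $z_i$ to a basis.

We now compute the expected number of independent $j$-tuples in the right kernel. This kernel lies in $\cX_1:=\{x:\beta_d(\cY_0,x)=0\}$, which has dimension $\kappa-u$ by (a). Also by (a), only tuples with independent images in $\cE$ can occur. These form a proportion $1-O(|\cX_0|/|\cX_1|)=1-o(1)$ of $\cX_1^j$. For $x\in\cX_1$ the functional $\beta_d(\cdot,x)$ factors through $\cE$. So by (c), such a tuple lies in the kernel with probability $2^{-j\kappa+\binom j2}$ if $\alpha(x_i,x_{i'})=0$ for all $i<i'$, and with probability zero otherwise.

The space $\cX_1$ has codimension $O(\sqrt L)$ in $\cX$, so the rank $r$ of $\alpha$ on $\cX_1$ tends to infinity. A nonempty product of the signs $(-1)^{\alpha(x_i,x_{i'})}$ has mean at most $2^{-r}$ in modulus, as one sees by first averaging over one of the variables that occur. Thus the orthogonality conditions hold for a proportion $2^{-\binom j2}+o(1)$ of $\cX_1^j$. The expected number is therefore $2^{-uj}+o(1)$.

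This is the expected number of surjections from the dual of the kernel onto $\F_2^j$. The same moment of $\mu_u$ is $2^{-uj}$, and convergence of these moments implies convergence of the distribution of the rank \cite[Theorem 3.1 and Lemma 3.2]{wood}. The first assertion follows.

For the second, we bound the expected number of nonzero pairs $(y,x)$ of kernel vectors which violate \eqref{balanced}. By (T1) and Hoeffding's inequality, violating pairs form a proportion $O(e^{-cL})$ of each of $\cY\times\{0\}$, $\{0\}\times\cX$ and $\cY\times\cX$. By (a), a nonzero kernel vector has nonzero image in $\cE$. By (c), a given nonzero vector lies in the relevant kernel with probability at most $2^{-\kappa}$, and a pair with $\bar y,\bar x$ distinct and nonzero does so with probability at most $2^{1-2\kappa}$. As $|\cX|,|\cY|\leq2^{\kappa+O(\sqrt L)}$, these cases contribute $o(1)$.

There remain the pairs with $\bar y=\bar x\neq0$. Write $y=x+y_0$ with $y_0\in\cY_0$. If both vectors lie in the kernels, then $\alpha(z,x)=\beta_d(y_0,z)$ for all $z\in\cX$. By (b), for each $y_0$ this confines $x$ to a set of size at most $2^{2-L/3}|\cX|$ which does not depend on $\Lambda$. The contribution is at most $|\cY_0|\,2^{2-L/3}|\cX|\,2^{-\kappa}=o(1)$.
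\end{proof}

\section{Step 2: The higher ranks}

Let $k\geq1$, and suppose that \eqref{ranks} holds for $k$. We prove it for $k+1$. If $\rho_k=0$ there is nothing to do, so assume that $\rho:=\rho_k\geq1$.

Let $M'$ be an $(n+u)\times n$ matrix over $\Z_2$, and suppose that the quotient of $\Z_2^n$ by its rows has $r_k=\rho$. Choose invertible matrices $\mathsf L,\mathsf R$ over $\Z_2$, \emph{depending only on $M'$ modulo $2^k$}, such that
\[ \mathsf LM'\mathsf R\equiv\begin{pmatrix}\Delta&0\\0&0\end{pmatrix}\pmod{2^k}, \]
where $\Delta$ is diagonal of size $n-\rho$ with entries in $\{1,2,4,\dots,2^{k-1}\}$. Let $y^1,\dots,y^{\rho+u}$ be the last rows of $\mathsf L$, and let $x^1,\dots,x^\rho$ be the last columns of $\mathsf R$. Modulo $2$ they are independent vectors in the left and right kernels of $M'$, respectively. Define a $(\rho+u)\times\rho$ matrix $B$ over $\F_2$ by
\[ B_{ij}:=2^{-k}y^iM'x^j\pmod2. \]
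Since $2^k\Delta^{-1}\equiv0\pmod2$, clearing the off-diagonal blocks of $\mathsf LM'\mathsf R$ does not change the lower right block modulo $2^{k+1}$. It follows that
\begin{equation}\label{next-rank}
r_{k+1}=\rho-\operatorname{rank}B.
\end{equation}

If $M'$ is Haar random, then $B$ is uniform given $M'$ modulo $2^k$. Moreover the law of the quotient tends to $\mu_u$ as $n\to\infty$; see \cite{fw} and \cite[Theorem 1.3]{wood}. Hence $\nu(\rho_1,\dots,\rho_{k+1})$ is $\nu(\rho_1,\dots,\rho_k)$ times the probability that a uniform $B$ has rank $\rho-\rho_{k+1}$.

Now let $B(d)$ be the matrix obtained from $M'(d)$, using the random choices of \S\ref{sec-symbols}. Expand the condition $r_{k+1}(d)=\rho_{k+1}$ in characters of $B(d)$, by means of \eqref{next-rank}. By the inductive hypothesis, the trivial character gives the main term of \eqref{ranks}. The left side of \eqref{ranks} does not depend on the random choices, so we may take expectations. What remains is the following.

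\begin{proposition}[\emph{Step 2}]
Let $\xi$ be a nonzero $(\rho+u)\times\rho$ matrix over $\F_2$, and let $h$ be a step function. Then
\[ \mathbf E\,\Big|\sum_{\substack{d\in\cD\\ r_j(d)=\rho_j\ (j\leq k)}}(-1)^{\xi\cdot B(d)}h(|d|)\Big|=o(N). \]
\end{proposition}

\begin{proof}
Put $m=k+1$, and fix $i_0,j_0$ with $\xi_{i_0j_0}=1$. The \emph{label} of a prime $a\in S\setminus\{a_0\}$ is the vector
\[ \big((y^i_a)_i,(x^j_a)_j\big)\in\F_2^{\rho+u}\times\F_2^\rho. \]
We ask for primes $p_0\in R_0,\dots,p_m\in R_m$ in $S\setminus\{a_0\}$ with labels
\begin{equation}\label{labels}
p_0:\ (e_{i_0},0),\qquad p_1:\ (0,e_{j_0}),\qquad p_2,\dots,p_m:\ (0,0).
\end{equation}
If $d$ is typical and $\beta_d$ is $2^{-2\rho-1}$-balanced, then Fourier inversion shows that every label occurs in every $S\cap R_i$. By Proposition \ref{step1}, such primes therefore exist for all $d$ outside a set of size $o(N)$ which does not depend on the random choices. Discard the $d$ for which they do not exist. For the others, \emph{select} the least suitable prime in each $R_i$, and write $d=d_0p_0\cdots p_m$. Discard also the $o(N)$ values of $d$ with $|S|>2L$; this is a condition on $d_0$.

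Fix $d_0$, and hence $S_0=S\setminus\{p_0,\dots,p_m\}$. Fix one of the progressions $P$ that make up $h$, of common difference $q$. Fix also dyadic ranges $p_i\in(X_i,2X_i]$, with $X_0\cdots X_m\leq N/|d_0|$. Let each $p_i$ vary over the primes of $R_i\setminus S_0$ in its range, and apply Lemma \ref{expansion}.

Let $\Phi_i$ record $M^{(i)}$ modulo $2^{k+1}$. Let it also record, for each $j\neq i$, the residue of $p_j$ modulo $8q$ and the number of elements of $S_0$ below $p_j$. Then $\Phi_i$ does not depend on $p_i$ and takes $\exp(O(L^3))$ values.

The tuple $\Phi=(\Phi_0,\dots,\Phi_m)$ determines $d$ modulo $8q$, the ordering of $S$, and $M'(d)$ modulo $2^k$. It therefore determines $r_1(d),\dots,r_k(d)$, the vectors $y^i$ and $x^j$, and whether $p_0,\dots,p_m$ are the selected primes of $d$. The only other condition in our sum is that $p_0\cdots p_m$ should lie in an interval $J$.

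Suppose that $U=\{p_0,\dots,p_m\}$ is the selected set. Substitute Lemma \ref{expansion} in the definition of $B$. The contribution of $M^{(0)}+\dots+M^{(m)}$ is determined by $\Phi$. Since $a_0\notin U$ and $\Theta$ has zero row sums, the contribution of $\Theta$ to $\xi\cdot B(d)$ is
\[ \sum_{\substack{a,b\in U\\a\neq b}}\Theta_{ab}\sum_{i,j}\xi_{ij}\,y^i_a\,(x^j_b-x^j_a)\pmod2. \]
By \eqref{labels}, the inner sum is odd exactly when $(a,b)=(p_0,p_1)$. So this contribution is the single symbol $[p_0;p_1,\{p_2,\dots,p_m\}]$.

Our summand is thus a $1$-bounded function of $\Phi$ times the function $\chi$ of Proposition \ref{symbols}. To work on the whole box of integers, give $\Phi_i$ one extra value, taken when some $p_j$ with $j\neq i$ is not in $R_j\setminus S_0$. By Lemma \ref{cylinder} and Proposition \ref{symbols}, the sum over $p_0,\dots,p_m$ has expected modulus at most
\[ \exp(O(L^3))\,X_0\cdots X_m\,\mathbf E\|\chi\|_\Box\ll\frac N{|d_0|}\exp\big(O(L^3)-(\log N)^c\big). \]
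Summing over $d_0$, the progressions and the dyadic ranges gives $o(N)$.
\end{proof}

By induction \eqref{ranks} holds for all $k$, and Proposition \ref{major} is proved.

\section{Step 3: Nilsequences}

We need two lemmas on nilsequences. The first is a form of the factorisation theorem of Green and Tao.

\begin{lemma}[Decomposition]\label{decomp}
Let $G/\Gamma$, $g$ and $F$ be as in Proposition \ref{nil}, and fix $B_0\geq1$. There are a number $Q$ with $\exp(L^3)\leq Q\leq\exp(O(L^3))$, and a partition of $[N]$ into at most $Q$ progressions $P$ of common difference at most $Q$, such that
\[ F(g(n)\Gamma)=c_P+F_P(g_P(n)\Gamma_P)+o(1)\qquad(n\in P). \]
Here $|c_P|\leq1$. The filtered nilmanifold $G_P/\Gamma_P$ has dimension and degree at most those of $G/\Gamma$, and has a $Q$-rational Mal'cev basis. The function $F_P$ has mean zero, $|F_P|\leq2$ and $\|F_P\|_{\Lip}\leq Q$. The polynomial orbit $(g_P(n)\Gamma_P)_{n\in[N]}$ is totally $Q^{-B_0}$-equidistributed.
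\end{lemma}

\begin{proof}
This is the reduction made in \cite[\S2]{gt-mobius}, started from the parameter $\exp(L^3)$ in place of $\log N$. Apply \cite[Theorem 1.19]{gt-nil} with a large exponent $B_1$. It gives $Q_1$ with $\exp(L^3)\leq Q_1\leq\exp(O_{B_1}(L^3))$, and a factorisation $g=\eps g'\gamma$. Here $\eps$ is $(Q_1,N)$-smooth, $\gamma$ is $Q_1$-rational with $\gamma(n)\Gamma$ of period at most $Q_1$, and $g'$ is totally $Q_1^{-B_1}$-equidistributed in a rational subnilmanifold.

Cut $[N]$ into $O(Q_1^3)$ progressions on which $\gamma(n)\Gamma=\gamma_P\Gamma$ is constant and $\eps$ varies by $O(1/Q_1)$, and put $g_P=\gamma_P^{-1}g'\gamma_P$. On $P$, the nilsequence is within $O(1/Q_1)$ of a function of $g_P(n)\Gamma_P$. By the Claim in \cite[\S2]{gt-mobius}, the rationality of the new basis and the Lipschitz norm of this function are $Q_1^{O(1)}$, and $g_P$ is totally $Q_1^{-cB_1+O(1)}$-equidistributed, with constants independent of $B_1$. Let $c_P$ be the mean of the function. Take $Q$ to be a suitable fixed power of $Q_1$, and take $B_1$ large in terms of $B_0$.
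\end{proof}

The second lemma is proved in Appendix \ref{app-box}.

\begin{lemma}[Multiplicative box norms]\label{box}
Given $m\geq1$ and bounds for the dimension and degree, there is a constant $C\geq1$ with the following property. Let $Q\geq2$ and $0<\delta\leq1/Q$. Let $X_0,\dots,X_m\geq\delta^{-C}$ be integers with product $X$, and suppose that $N\geq X^C$. Let $G/\Gamma$ have a $Q$-rational Mal'cev basis, and let $F$ have mean zero, $|F|\leq2$ and $\|F\|_{\Lip}\leq Q$. Suppose that the polynomial orbit $(g(n)\Gamma)_{n\in[N]}$ is totally $X^{-C}$-equidistributed. Let $P\subseteq[N]$ be a progression of common difference at most $Q$, and put $\Psi(n):=1_P(n)F(g(n)\Gamma)$. Then the functions $\Psi_n(x):=\Psi(nx_0\cdots x_m)$, on the integer points of $\prod_i(X_i,2X_i]$, satisfy
\[ \E_{n\leq N/X}\|\Psi_n\|_\Box^{2^{m+1}}\ll\delta. \]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{nil}]
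Choose $k\geq1$ with $2^{k-1}A=0$, and put $m=k+1$. Then $f_A(n)$ depends only on $\cC(\pm n)/2^k\cC(\pm n)$. Fix a small $\eps>0$. Apply Lemma \ref{decomp}, with $B_0$ to be chosen. The function $\sum_Pc_P1_P$ is a step function, so by Proposition \ref{major} it contributes $o(N)$. Put $\Psi^P(n):=1_P(n)F_P(g_P(n)\Gamma_P)$. It remains to show that
\begin{equation}\label{minor}
\sum_P\sum_{n\leq N}f_A(n)\Psi^P(n)\ll\eps N+o(N),
\end{equation}
with an implied constant independent of $\eps$.

Let $C$ be as in Lemma \ref{box}. Put $\delta:=Q^{-2^{m+2}}$, $Y_0:=2\delta^{-C}$ and $Y_{i+1}:=Y_i^{1/\eps}$. Each $Y_i$ with $i\leq m+1$ is at most a power of $Q$ whose exponent does not depend on $B_0$. We may therefore choose $B_0$ so that $Q^{B_0}\geq Y_{m+1}^{(m+1)C}$. Note that $Y_{m+1}=N^{o(1)}$.

Call $n$ \emph{good} if it has at most $2L$ distinct prime factors, is not divisible by the square of a prime greater than $Y_0$, and has a prime factor in each of the intervals $(Y_i,Y_{i+1}]$, $0\leq i\leq m$. By the sieve bound \eqref{sieve} below, all but $O(\eps N)+o(N)$ of the $n\leq N$ are good. As the progressions $P$ are disjoint, we may restrict \eqref{minor} to good $n$.

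Write a good $n$ in all possible ways as $n_0p_0\cdots p_m$, with primes $p_i\in(Y_i,Y_{i+1}]$. The number of ways is $\prod_i(1+\omega_i(n_0))$, where $\omega_i$ counts the prime factors in the $i$th interval. This weight depends only on $n_0$. So the part of \eqref{minor} belonging to $P$ is bounded by
\begin{equation}\label{multi}
\sum_{n_0}\Big|\sum_{\substack{p_i\in(Y_i,Y_{i+1}]\\p_i\nmid n_0}}f_A(n_0p_0\cdots p_m)\Psi^P(n_0p_0\cdots p_m)\Big|,
\end{equation}
where $n_0$ has at most $2L$ distinct prime factors.

Split the $p_i$ into dyadic ranges $(X_i,2X_i]$ and into residue classes modulo $8$. Put $X=X_0\cdots X_m$; only $n_0\leq N/X$ can contribute. For fixed $n_0$, the residue classes fix $2^*$, and
\[ \Q(\sqrt{\pm n_0p_0\cdots p_m})=K_{S_0\cup\{p_0,\dots,p_m\}} \]
for a fixed set $S_0$ of size $O(L)$. By Lemmas \ref{presentation}(i) and \ref{expansion}, $f_A(n_0p_0\cdots p_m)$ is a function of the matrices $M^{(i)}$ modulo $2^k$. Each of these takes $\exp(O(L^2))$ values and does not depend on $p_i$. We extend to the whole box of integers as in Step 2. By Lemma \ref{cylinder}, the inner sum is at most $\exp(O(L^2))X\|\Psi^P_{n_0}\|_\Box$.

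The hypotheses of Lemma \ref{box} hold by our choice of parameters. With H\"older's inequality, it gives
\[ \sum_{n_0\leq N/X}X\|\Psi^P_{n_0}\|_\Box\ll N\delta^{1/2^{m+1}}=NQ^{-2}. \]
There are $\exp(O(L))$ choices of ranges and classes, so \eqref{multi} is at most $NQ^{-2}\exp(O(L^2))$. Finally, there are at most $Q$ progressions, and $Q\geq\exp(L^3)$. This proves \eqref{minor}.
\end{proof}

The proofs of Theorems \ref{uniform} and \ref{main} are now complete, apart from the three results deferred to the appendices.

\appendix

\section{Typical integers}\label{app-typical}

We show that almost all $d\in\cD$ satisfy Definition \ref{typical-def}. The sum of $1/p$ is $4\log L+O(1)$ over $p\leq Z$, is $L/2+O(1)$ over the primes $p\leq N$ congruent to $3$ modulo $4$, and is at least $L/(10m)-O(1)$ over each $R_i$. The bounds on numbers of primes in (T1) follow from the Tur\'an--Kubilius inequality. If $|d|\geq\sqrt N$ and $|S|\leq2L$, then $a_0\geq N^{1/(4L)}$, which lies beyond every $R_i$.

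For (T2) we use the standard upper bound sieve estimate: for any set $\mathcal Q$ of primes up to $x$,
\begin{equation}\label{sieve}
\#\{n\leq x:p\nmid n\text{ for all }p\in\mathcal Q\}\ll x\exp\Big(-\sum_{p\in\mathcal Q}\frac1p\Big).
\end{equation}
Suppose that (T1) holds and (T2) fails for $a$. Then $|a|\leq\exp(L^5)$, and $\chi=\leg{4a}{\cdot}$ is a nonprincipal real character. For $x\geq\exp(L^{11})$, \cite[Chapter 20]{davenport} gives
\[ \sum_{p\leq x}\chi(p)\log p=-\frac{x^\beta}{\beta}+O\big(x\exp(-c\sqrt{\log x})\big), \]
the first term being present only if $\chi$ has an exceptional zero $\beta$. That term is decreasing in $x$. By partial summation, the sum of $\chi(p)/p$ over $\exp(L^{11})<p\leq N^{1/4}$ is therefore bounded above by a constant. So the primes in this range with $\chi(p)=-1$ have $\sum1/p\geq L/3$.

None of these primes divides $d$, while the odd part of $a$ does. By \eqref{sieve} there are $O(Ne^{-L/3}/|a|)$ such $d$. The sum of $1/|a|$ over squarefree $a$ with no prime factor above $Z$ is $O(L^4)$. The total is $o(N)$.

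\section{Legendre symbols between large primes}\label{app-legendre}

We prove Lemma \ref{legendre}. The input is the bilinear estimate \cite[Lemma 2]{fi}: for $1$-bounded coefficients supported on odd primes,
\begin{equation}\label{bilinear}
\sum_{p\leq X}\sum_{p'\leq X'}\alpha_p\alpha'_{p'}\leg p{p'}\ll XX'\min(X,X')^{-1/6}(\log3XX')^{7/6}.
\end{equation}
Since $\exp(O(L^3))=Z^{o(1)}$, we may assume that $h$ is the indicator of one progression, of common difference $q$.

Choose two positions in $S^+$ whose symbol occurs in $\zeta$. Call the primes in these positions $p<p'$, and write $d=d_0pp'$. Fix $d_0$, and fix the residues of $p$ and $p'$ modulo $8q$. The requirements on positions and shape then become separate conditions on $p$ and on $p'$, together with $p<p'$. The other symbols in $\zeta$ involve at most one of $p$ and $p'$. Our sum therefore has the form
\[ \sum_{p<p',\ pp'\in J}\alpha_p\alpha'_{p'}\leg p{p'}, \]
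where $J$ is an interval and the coefficients are $1$-bounded and supported above $Z$.

Restrict to $p\in(X,2X]$ and $p'\in(X',2X']$, where $X,X'\geq Z/2$ and $XX'\leq N/|d_0|$. Cut each range into $H=\lfloor Z^{1/20}\rfloor$ equal parts. The boundary of the region consists of three monotone curves. They meet $O(H)$ of the small rectangles, and these contribute $O(XX'/H)$. Applying \eqref{bilinear} to the other rectangles, we obtain the bound
\[ O\big(XX'(H^{-1}+H^2Z^{-1/6}\log^2N)\big)\ll\frac N{|d_0|}Z^{-1/20}. \]
Summing over the dyadic ranges, the residues and $d_0$ gives $NZ^{-1/20+o(1)}$, as required.

\section{Box norms of equidistributed nilsequences}\label{app-box}

We prove Lemma \ref{box}. Let $s$ be the degree. Exponents written $O(1)$ depend only on $m$, $s$ and the dimension, and not on $C$.

We regard a horizontal character as a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subseteq\Z$. Then $\eta(g(n))$ is a real polynomial of degree at most $s$. Let $\alpha_j(\eta)$ be its coefficient of $n^j$; this is additive in $\eta$. We use the quantitative Leibman theorem of Green and Tao \cite[Theorem 2.9]{gt-nil}. It states that if a nilmanifold has a $1/\delta$-rational Mal'cev basis and a polynomial orbit $(g(l)\Gamma)_{l\in[N']}$ is not $\delta$-equidistributed, then there is a nonzero $\eta$ with $|\eta|\leq\delta^{-O(1)}$ and
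\[ \eta(g(l))=\sum_{j=0}^s\beta_j\binom lj,\qquad\|\beta_j\|\leq\delta^{-O(1)}(N')^{-j}\quad(1\leq j\leq s). \]

For a pair $(x,x')$ of points of the box, let $z_\omega$ be the product of the coordinates of $x^\omega$. The quantity to be bounded is the average over $(x,x')$ of
\begin{equation}\label{corr}
\E_{n\leq N/X}\prod_{\omega\in\{0,1\}^{m+1}}\Psi^{[\omega]}(z_\omega n).
\end{equation}
It suffices to derive a contradiction from the assumption that \eqref{corr} has modulus at least $\delta$ for a proportion at least $\delta$ of the pairs.

Fix such a pair, and let $q$ be the common difference of $P$. The conditions $z_\omega n\in P$ restrict $n$ to an interval and to certain classes modulo $q$. Pass to one class $n=ql+a$, with $-q<a\leq0$, and write the interval as a difference of two initial segments. We find $N'$ with $\delta^2N/X\ll N'\leq N/X$ and
\[ \Big|\E_{l\in[N']}\prod_\omega F^{[\omega]}\big(g(z_\omega(ql+a))\Gamma\big)\Big|\gg\delta^2. \]
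The tensor product of the $F^{[\omega]}$ has mean zero on $(G/\Gamma)^{2^{m+1}}$, and has Lipschitz norm $Q^{O(1)}$. The quantitative Leibman theorem therefore applies on this product. It gives horizontal characters $\eta_\omega$ of $G$, not all zero and of size $\delta^{-O(1)}$, such that $\sum_\omega\eta_\omega(g(z_\omega(ql+a)))$ has binomial coefficients $\beta_j$ as above.

Substitute $l=(n-a)/q$. Each $s!\,q^s\binom{(n-a)/q}j$ is a polynomial in $n$ of degree $j$, with integer coefficients of size $O(q^s)$. Since $q\leq1/\delta\leq X$, we obtain
\begin{equation}\label{relation}
\Big\|s!\,q^s\sum_\omega z_\omega^j\,\alpha_j(\eta_\omega)\Big\|\leq X^{O(1)}N^{-j}\qquad(1\leq j\leq s).
\end{equation}
By the pigeonhole principle, the same tuple $(\eta_\omega)$ serves for a set $\Sigma$ of pairs $(x,x')$ of density at least $\delta^{O(1)}$.

Fix $j$. The $z_\omega^j$ are distinct monomials in the coordinates of $x$ and $x'$. A nontrivial linear combination of them is thus a nonzero polynomial of bounded degree, and it vanishes on a proportion $O(1/\min_iX_i)=O(\delta^C)$ of all pairs. If $C$ is large it cannot vanish on all of $\Sigma$. Hence the vectors $(z_\omega^j)_\omega$ arising from $\Sigma$ span $\Q^{2^{m+1}}$. Choose a basis from among them. Its determinant $\Delta_j$ is a nonzero integer of size $X^{O(1)}$, and Cramer's rule applied to \eqref{relation} gives
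\[ \|\Delta_j\,s!\,q^s\alpha_j(\eta_\omega)\|\leq X^{O(1)}N^{-j}\qquad\text{for every }\omega. \]

Pick $\omega$ with $\eta_\omega\neq0$, and put $\eta:=\Delta_1\cdots\Delta_s\,s!\,q^s\eta_\omega$. Then $0<|\eta|\leq X^{O(1)}$, and $\|\alpha_j(\eta)\|\leq X^{O(1)}N^{-j}$ for $1\leq j\leq s$. The function $e^{2\pi i\eta}$ on $G/\Gamma$ has mean zero and Lipschitz norm $X^{O(1)}$. Yet along $g(n)\Gamma$ it stays within $1/2$ of its value at $n=0$ throughout an initial segment of $[N]$ of length $NX^{-O(1)}$. For large $C$ this contradicts total $X^{-C}$-equidistribution. \qed

\begin{thebibliography}{99}

\bibitem{bns} L. Babai, N. Nisan and M. Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. \textbf{45} (1992), 204--232.

\bibitem{cl} H. Cohen and H. W. Lenstra, Jr., \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. \textbf{1068}, Springer, 1984, 33--62.

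\bibitem{davenport} H. Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem{fk} \'E. Fouvry and J. Kl\"uners, \emph{On the $4$-rank of class groups of quadratic number fields}, Invent. Math. \textbf{167} (2007), 455--513.

\bibitem{fk-spiegel} \'E. Fouvry and J. Kl\"uners, \emph{On the Spiegelungssatz for the $4$-rank}, Algebra Number Theory \textbf{4} (2010), 493--508.

\bibitem{fh} N. Frantzikinakis and B. Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. \textbf{30} (2017), 67--157.

\bibitem{fi} J. Friedlander and H. Iwaniec, \emph{Ternary quadratic forms with rational zeros}, J. Th\'eor. Nombres Bordeaux \textbf{22} (2010), 97--113.

\bibitem{fw} E. Friedman and L. C. Washington, \emph{On the distribution of divisor class groups of curves over a finite field}, Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989, 227--239.

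\bibitem{gerth4} F. Gerth III, \emph{The $4$-class ranks of quadratic fields}, Invent. Math. \textbf{77} (1984), 489--515.

\bibitem{gerth-ext} F. Gerth III, \emph{Extension of conjectures of Cohen and Lenstra}, Exposition. Math. \textbf{5} (1987), 181--184.

\bibitem{gt-u3} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. \textbf{51} (2008), 73--153.

\bibitem{gt-linear} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{gt-nil} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{gt-mobius} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. \textbf{175} (2012), 541--566.

\bibitem{gtz-u4} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^4$-norm}, Glasg. Math. J. \textbf{53} (2011), 1--50.

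\bibitem{gtz} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem{iizuka} Y. Iizuka, \emph{On the class number divisibility of pairs of imaginary quadratic fields}, J. Number Theory \textbf{184} (2018), 122--127.

\bibitem{katai} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem{lo} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, Algebraic number fields (Durham, 1975), Academic Press, 1977, 409--464.

\bibitem{matthiesen} L. Matthiesen, \emph{Generalized Fourier coefficients of multiplicative functions}, Algebra Number Theory \textbf{12} (2018), 1311--1400.

\bibitem{morishita} M. Morishita, \emph{Knots and primes: an introduction to arithmetic topology}, Springer, 2012.

\bibitem{smith17} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

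\bibitem{smith1} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

\bibitem{smith2} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, arXiv:2207.05143.

\bibitem{stark} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.

\bibitem{wood} M. M. Wood, \emph{Random integral matrices and the Cohen--Lenstra heuristics}, Amer. J. Math. \textbf{141} (2019), 383--398; numbering as in arXiv:1504.04391.

\bibitem{xz} Y. Xu and X. Zhu, \emph{Asymptotic independence of class-group $4$-ranks in correlated pairs of imaginary quadratic fields}, arXiv:2608.00387.

\end{thebibliography}

\end{document}
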